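# Escaping orbits of smooth outer billiards on $\mathbb R^4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth, strictly convex tables in $\mathbb R^{2n}$, $n\ge2$, arbitrarily close to the ball, whose outer billiard map has an orbit tending to infinity. We regard the map as an implicit midpoint rule and perturb a collective Hamiltonian, for which the rule descends through the Hopf fibration. We also determine how fast an orbit can escape: it can outgrow a given function if and only if that function grows more slowly than every power of time.

**MSC 2020:** 37C83, 37J40, 53D20, 65P10

## 1. Introduction

The stability problem for outer billiards, which goes back to Neumann [11] and Moser [10], asks whether all orbits around a given convex table are bounded. In the plane, a point moves by reflection in the point where a supporting line through it touches the table. The answer then depends on the regularity of the table:

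1. If the boundary is sufficiently smooth and positively curved, then there are invariant curves arbitrarily far away, and all orbits are bounded (Moser [10], Douady [5]).
2. If the table is the Penrose kite, then there are unbounded orbits (Schwartz [13]).
3. If the table is a half-disc, then an open set of points escapes to infinity (Dolgopyat and Fayad [4]).

Both of these unstable tables have corners.

Tabachnikov [15] extended the outer billiard map to smooth, strictly convex tables in the symplectic space $\mathbb R^{2n}$. For $n\ge2$, invariant tori no longer separate the phase space, and to our knowledge it has remained open whether such a table can have an unbounded orbit. The closest result we know is due to Albers, Chavez Caliz, and Tabachnikov [1]. They approximate the second iterate of the map at infinity by a Hamiltonian flow, and show that the distance to the origin after $k$ steps is $O(\sqrt k)$.

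Here we show that escaping orbits exist for every $n\ge2$, so the Moser–Douady theorem holds only in the plane. We also improve the bound $O(\sqrt k)$ to $O(k^\varepsilon)$ for every $\varepsilon>0$, and prove that no further improvement is possible.

The construction rests on an idea of McLachlan, Modin, and Verdier [9]. They showed that a symplectic Runge–Kutta method, applied to a *collective Hamiltonian* on $\mathbb C^2$, conserves $|z|$ and descends through the Hopf map. Up to sign, the outer billiard map is such a method. For a collective table, the dynamics at each radius therefore reduces exactly to a map of $S^2$. The Hopf fibres also provide a spare coordinate, which allows a perturbation of the table to act on different radii separately.

Drift along homoclinic loops is Arnold's mechanism [2]. Douady [6] produced instability by flat perturbations, and the synchronisation of small kicks with long returns is an idea of Herman, developed by Marco and Sauzin [8]. For ordinary billiards inside a convex body, Arnold diffusion was established by Clarke and Turaev [3]. The difficulty specific to our problem is that one compact hypersurface determines the map at all distances.

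The results are stated in Section 2. Section 3 sets up the geometry and Section 4 contains the proofs. Section 5 treats tables near the ball, and Section 6 discusses other regularity classes. Two computations are deferred to appendices.

## 2. Main result

Equip $\mathbb C^n$ with the real inner product $\langle\cdot,\cdot\rangle$ and the symplectic form $\omega(u,v)=\langle iu,v\rangle$. The Hamiltonian vector field of $H$ is $X_H=i\nabla H$.

A *table* is a compact convex set $\Omega\subset\mathbb C^n$, with $0$ in its interior, whose boundary is $C^\infty$ and has positive definite second fundamental form. Let $\nu$ be the outer unit normal. Every $z\notin\Omega$ can be written uniquely as $z=x+t\,i\nu(x)$ with $x\in\partial\Omega$ and $t>0$ [15]. The *outer billiard map* is
$$T\colon\ x+t\,i\nu(x)\longmapsto x-t\,i\nu(x).$$

We describe a table by its *Hamiltonian*
$$H(z)=2\max_{x\in\Omega}\langle x,-iz\rangle .$$
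The Hamiltonians of tables are exactly the smooth, positive, $1$-homogeneous functions on $\mathbb C^n\setminus\{0\}$ whose Hessian at each $z$ is positive definite on $z^\perp$ [12, §2.5]. This condition is $C^2$-open. Norms and neighbourhoods always refer to restrictions to the unit sphere.

A table in $\mathbb C^2$ is *collective* if $H=G\circ\pi$ on $S^3$, where $G\in C^\infty(S^2)$ and
$$\pi\colon S^3\to S^2,\qquad \pi(z_1,z_2)=\big(2\bar z_1z_2,\ |z_1|^2-|z_2|^2\big)$$
is the Hopf map. We say that $G$ has a *loop* if its Hamiltonian flow has an orbit $\Gamma$ homoclinic to a nondegenerate saddle $p$ of $G$.

A function $\psi\colon\mathbb N\to(0,\infty)$ is *subpolynomial* if $\psi(k)=O(k^\varepsilon)$ for every $\varepsilon>0$.

**Theorem 2.1.** *Let $\Omega\subset\mathbb C^2$ be a collective table for which $G$ has a loop, and let $\psi$ be subpolynomial. Then every $C^\infty$-neighbourhood of $\Omega$ contains a centrally symmetric table with an orbit satisfying*
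$$|T^kz|\to\infty\qquad\text{and}\qquad |T^kz|\ge\psi(k)\quad\text{for all }k\ge1 .$$

The restriction on $\psi$ is necessary.

**Theorem 2.2.** *For every table $\Omega\subset\mathbb C^n$, $n\ge2$, and every $\varepsilon>0$, there is a constant $C$ such that $|T^kz|\le C(|z|+k^\varepsilon)$ for all $z\notin\Omega$ and $k\ge1$.*

The ball is a limit of collective tables with loops, and the examples extend to higher dimensions.

**Corollary 2.3.** *Let $n\ge2$. There is a table in $\mathbb C^n$ with an orbit satisfying $|T^kz|\ge\psi(k)$ for all $k\ge1$ if and only if $\psi$ is subpolynomial. In that case the table can be chosen arbitrarily $C^\infty$-close to the unit ball, with the orbit tending to infinity.*

## 3. Preliminaries

We first relate outer billiards to the midpoint rule, and then describe a collective table near its loop. We write $O(h^\infty)$ for a quantity that is $O(h^L)$ for every $L$.

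### 3.1. The midpoint rule

**Lemma 3.1.** *We have $z\notin\Omega$ and $z'=-Tz$ if and only if $z+z'\neq0$ and*
$$z'-z=X_H\Big(\frac{z+z'}2\Big).\tag{1}$$

*Proof.* Each $m\ne0$ is uniquely of the form $t\,i\nu(x)$ with $x\in\partial\Omega$ and $t>0$. The gradient of the support function of $\Omega$ at $-im=t\nu(x)$ is $x$, so $X_H(m)=-2x$. The solution of (1) with midpoint $m$ is therefore $z=x+m$, $z'=-(x-m)$. ∎

We call a solution $(z,z')$ of (1) a *step* for $H$. If $H$ is even, then $T$ commutes with $z\mapsto -z$. A sequence $Z_0,Z_1,\dots$ of consecutive steps then satisfies $T^kZ_0=(-1)^kZ_k$.

Let $\Phi_h\colon w\mapsto w'$ be the midpoint rule $w'-w=hX_H((w+w')/2)$. It is symplectic [7, §VI.3], has order two, and is smooth in $(h,w)$ near $\{0\}\times(\mathbb C^n\setminus\{0\})$. Since $X_H$ is $0$-homogeneous,
$$\Phi_h(w)=-h\,T(w/h)\qquad\text{for } h>0.\tag{2}$$
Thus radius $1/h$ for the billiard corresponds to step size $h$ on the unit sphere.

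### 3.2. Modified Hamiltonians

We use backward error analysis [7, §§IX.1, IX.3] in the following form. Let $n\ge2$, and let $\Psi_h$ be a family of symplectic maps with $\Psi_0=\mathrm{id}$, smooth in $(h,w)$ near $\{0\}\times(\mathbb C^n\setminus\{0\})$. Then there are unique vector fields $f_j$ on $\mathbb C^n\setminus\{0\}$ such that, for every $L$,
$$\Psi_h=\exp(hf_1+\dots+h^Lf_L)+O(h^{L+1})\tag{3}$$
uniformly on compact sets. Each $f_j$ is locally Hamiltonian. Since $\mathbb C^n\setminus\{0\}$ is simply connected, $f_j=X_{H_j}$ for a globally defined function $H_j$.

### 3.3. Collective tables

For the rest of this section, $H$ is collective and $G$ has a loop $\Gamma$ at $p$. The first part of the next lemma is the midpoint case of the descent theorem in [9].

**Lemma 3.2.** *For small $|h|$ the following hold.*

*(a) The map $\Phi_h$ conserves $|w|$, commutes with $w\mapsto e^{i\beta}w$, and descends to a map $\varphi_h$ that is jointly smooth in $h$ and the point:*
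$$\begin{array}{ccc}S^3&\xrightarrow{\ \Phi_h\ }&S^3\\ \pi\downarrow\ \ &&\ \ \downarrow\pi\\ S^2&\xrightarrow{\ \varphi_h\ }&S^2\end{array}$$
*The vector field $Y=\partial_h\varphi_h|_{h=0}$ is a nonzero constant multiple of the Hamiltonian vector field of $G$.*

*(b) On the fibre over $p$, the map $\Phi_h$ is rotation by $\alpha(h)=2\arcsin(hG(p)/2)$. In particular $\varphi_h(p)=p$.*

*(c) There is a smooth family $G_h=G+O(h^2)$ of functions on $S^2$ with $G_h\circ\varphi_h-G_h=O(h^\infty)$.*

*Proof.* (a) With $m=(w+w')/2$ we have $|w'|^2-|w|^2=-2h\langle im,\nabla H(m)\rangle$. This vanishes because $H$ is $\mathrm U(1)$-invariant. The defining equation of $\Phi_h$ is $\mathrm U(1)$-invariant, so $\Phi_h$ is equivariant and descends.

On $S^3$, the gradient $\nabla H(w)$ is the sum of $G(\pi w)w$ and a horizontal vector that projects to a constant multiple of $\nabla G$. Multiplication by $i$ on horizontal vectors projects to rotation by a right angle. This gives the description of $Y$.

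(b) On the complex line over $p$ we have $X_H(z)=G(p)\,iz/|z|$. Hence $w'=e^{i\alpha}w$ solves the midpoint equation when $2\sin(\alpha/2)=hG(p)$.

(c) Apply (3) to $\Phi_h$. Since the method has order two, we may take $H_1=H$ and $H_2=0$. By uniqueness the $f_j$ are $\mathrm U(1)$-invariant, and after averaging so are the $H_j$. The function $\sum_{j\le L}h^{j-1}H_j$ changes by $O(h^{L+1})$ under $\Phi_h$. By Borel's lemma there is a smooth family $G_h$ such that $G_h\circ\pi$ has Taylor series $\sum_j h^{j-1}H_j|_{S^3}$. ∎

The next lemma is a version of Shilnikov's boundary value problem [14], uniform in $h$. It is proved in Appendix A.

**Lemma 3.3.** *There are $\lambda>0$ and a chart $(x,y)$ centred at $p$ in which $G=G(p)+xy$, the $x$-axis is stable for $Y$, and the $y$-axis is unstable, with the following property. Let $d>0$ and $h>0$ be sufficiently small. For every $J\ge1$ and all $x_0,y_J\in[-d/4,d/4]$, there is an orbit $(x_j,y_j)_{0\le j\le J}$ of $\varphi_h$ with these boundary values. It depends continuously on $(h,x_0,y_J)$ and satisfies*
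$$\max(|x_j|,|y_j|)\le\tfrac d2\big(\sigma^j+\sigma^{J-j}\big),\qquad\sigma=1-\lambda h/2.\tag{4}$$

### 3.4. Coordinates on the loop

Fix $q\in\Gamma$ and a function $\tau$ near $q$ with $\tau(q)=0$ and $Y\tau=1$. Put $g=G-G(p)$. Then $(\tau,g)$ is a chart at $q$.

Remove from $S^2$ one point outside $\overline\Gamma$. Over the rest, the Hopf fibration is trivial, so there is a smooth angle $\theta$ with $\theta(e^{i\beta}w)=\theta(w)+\beta$. The function $X_H\theta$ is constant on fibres and $Y(q)\neq0$. By adding to $\theta$ a function of $\pi w$, we can therefore arrange that $X_H\theta=0$ near $\pi^{-1}(q)$.

Near this fibre, $(\tau,g,\theta)$ are coordinates on $S^3$ in which $X_H=\partial_\tau$ and $iw=\partial_\theta$. We extend them $0$-homogeneously. If $w\in S^3$ has coordinates $(\tau,g,\theta)$, then $\Phi_h(w)$ and the midpoint $\frac12(w+\Phi_hw)$ have coordinates
$$(\tau+h,g,\theta)+O(h^2)\qquad\text{and}\qquad(\tau+h/2,g,\theta)+O(h^2).\tag{5}$$

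By the implicit function theorem, the conditions
$$\tau=-h/2,\qquad G_h\circ\pi=G_h(p),\qquad\theta=h$$
define a smooth curve $\gamma^-(h)\in S^3$ for small $|h|$, on which $g=O(h^2)$. Put $\gamma^+(h)=\Phi_h(\gamma^-(h))$ and $a=\gamma^\pm(0)$. Then
$$\gamma^\pm(h)=a+h\big(ia\pm\tfrac12X_H(a)\big)+O(h^2),\qquad G_h(\pi\gamma^\pm(h))=G_h(p)+O(h^\infty).\tag{6}$$

For $h>0$, the points $u^\pm(h)=\gamma^\pm(h)/h$ form a step $(u^-,u^+)$ for $H$ at radius $1/h$. Its midpoint has coordinates $(0,0,h)+O(h^2)$. The radius is thus recorded in the position along the fibre, where a homogeneous perturbation of $H$ can detect it.

## 4. Proofs

The proof of Theorem 2.1 has three parts:

1. In Section 4.1 we join $u^+(h)$ to $u^-(h)$, with arbitrary phases and small errors, by an unperturbed orbit of polynomial length.
2. In Section 4.2 we perturb $H$ so that the step from $u^-$ to $u^+$ increases the radius.
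3. In Section 4.3 we alternate these pieces and remove the errors.

Theorem 2.2 is proved in Section 4.4.

### 4.1. Returns

For small $b>0$, let $U_b$ denote the box $\{|\tau|<b,\ |g|<b\}$ in $S^2$, and also the cone over its preimage in $S^3$.

**Proposition 4.1.** *There is $b>0$ such that, for each integer $P\ge2$, the following holds for all sufficiently small $h>0$. For any $\beta^+,\beta^-\in\mathbb R$ there is a sequence $Z_0,\dots,Z_\ell$ of consecutive steps for $H$, all points having the same norm, such that:*

*(a) $\ell\le h^{-P-5}$, $\ |Z_0-e^{i\beta^+}u^+(h)|\le h^P$, and $|Z_\ell-e^{i\beta^-}u^-(h)|\le h^P$.*

*(b) Every midpoint $m=\frac12(Z_j+Z_{j+1})$ that lies in $U_b$ satisfies $|\tau(m)|\ge h/2$, and $\theta(m)-\beta^\pm\in[h/2,2h]$ modulo $2\pi$ for one of the two signs.*

*Proof.* Fix $b$ small, as specified at the end of the proof. Fix $d$ in Lemma 3.3 so that $D=[-d,d]^2$ is disjoint from $\overline{U_{3b}}$ and $\theta$ is defined over $D$. Choose $T_\pm>0$ such that $\exp(T_+Y)q$ lies on the $x$-axis with $|x|=d/8$, and $\exp(-T_-Y)q$ lies on the $y$-axis with $|y|=d/8$. Put
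$$k_\pm=\lfloor T_\pm/h\rfloor,\qquad J=\lceil h^{-P-4}\rceil,\qquad\ell=k_++J+k_-\le h^{-P-5}.$$
We keep these integers fixed and let the step size $h'$ vary in $[h,h+h^{P+3}]$. All estimates below are uniform in $h'$ and $\beta^\pm$. For $|j|=O(1/h)$, the maps $\varphi_{h'}^j$ are uniformly Lipschitz and lie within $O(h)$ of $\exp(jhY)$.

*The orbit on $S^2$.* The points
$$c^\pm=\varphi_{h'}^{\pm k_\pm}\big(\pi\gamma^\pm(h')\big)$$
lie within $O(h)$ of $\exp(\pm T_\pm Y)q$. By (6) and Lemma 3.2(c), $G_{h'}(c^\pm)=G_{h'}(p)+O(h^\infty)$.

Apply Lemma 3.3 with step size $h'$, $x_0=x(c^+)$, and $y_J=y(c^-)$. By (4), the middle of the resulting orbit lies within $O(h^\infty)$ of $p$. Since $J$ is polynomial in $1/h$, Lemma 3.2(c) gives $G_{h'}=G_{h'}(p)+O(h^\infty)$ along the whole orbit.

On the segment $\{x=x_0\}\cap D$, the derivative $\partial_yG_{h'}=x_0+O(h^2)$ is bounded away from zero. Hence $(x_0,y_0)=c^++O(h^\infty)$. In the same way, $(x_J,y_J)=c^-+O(h^\infty)$.

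Extend the orbit by $k_+$ steps backwards and $k_-$ steps forwards. The extended orbit depends continuously on $h'$. It starts within $O(h^\infty)$ of $\pi\gamma^+(h')$ and ends within $O(h^\infty)$ of $\pi\gamma^-(h')$.

*The phase.* Lift this orbit to an orbit $w_0,\dots,w_\ell$ of $\Phi_{h'}$ with $\theta(w_0)=\beta^++\theta(\gamma^+(h'))$. By equivariance,
$$\theta(\Phi_hw)=\theta(w)+A(\pi w,h)$$
over a neighbourhood of $\overline\Gamma\cup D$, where $A$ is smooth and real-valued, $A(\cdot,0)=0$, and $A(p,h)=\alpha(h)$. Thus $A=O(h)$, and on $D$ we have $|A-\alpha(h)|\le Ch\max(|x|,|y|)$. Summing with (4) gives
$$\sum_{j<\ell}A(\pi w_j,h')=J\alpha(h')+O(1).$$
The left side is continuous in $h'$. As $h'$ crosses its interval, $J\alpha(h')$ increases by at least $G(p)/h$. By the intermediate value theorem, some $h'$ gives
$$\theta(w_\ell)=\beta^-+\theta(\gamma^-(h'))\pmod{2\pi}.$$
For this $h'$ put $Z_j=w_j/h'$. The endpoints lie within $O(h^\infty)$ of $e^{i\beta^\pm}u^\pm(h')$, and $u^\pm(h')-u^\pm(h)=O(h^{P+1})$. This proves (a).

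*The midpoints.* The midpoints of the middle part project to within $O(h)$ of $D$, so they miss $U_b$. The first part follows $\exp(jhY)q$ within $O(h)$, and $\Gamma$ crosses $U_{2b}$ only once. Hence its $j$th midpoint $m$ can lie in $U_b$ only if $jh<2b$. For such $j$, repeated use of (5) gives
$$|\tau(m)-(j+1)h|+|\theta(m)-\beta^+-h|\le C(j+1)h^2\le3Cbh .$$
For small $h$, the constant $C$ can be taken independent of $b$ and $P$. We choose $b$ with $3Cb\le1/2$, and (b) follows for the first part. The last part is treated in the same way, counting backwards from $w_\ell$. ∎

### 4.2. Kicks

If $H$ is $1$-homogeneous, its Hessian at $m$ annihilates $m$. Differentiating (1) shows that every curve of steps $(z^-(s),z^+(s))$ satisfies
$$\omega(\dot z^+-\dot z^-,\,z^++z^-)=0.\tag{7}$$
We deform the curve $(u^-,u^+)$ subject to this constraint, using the freedom to rotate along the fibre.

**Proposition 4.2.** *For each integer $N\ge5$ there are a smooth function $\kappa$ near $0$, with $1<\kappa<2$, and a smooth $1$-homogeneous function $K$ on a conical neighbourhood of $a$, with the following properties. For small $s>0$ put*
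$$z^-(s)=u^-\big(s+\kappa(s)s^N\big),\qquad z^+(s)=e^{is^N}u^+(s),\qquad m(s)=\tfrac12\big(z^-(s)+z^+(s)\big).$$

*(a) $z^+(s)-z^-(s)=X_{H+K}(m(s))$.*

*(b) The point $m(s)$ has coordinates $(0,0,s)+O(s^2)$, and $\frac{d}{ds}\theta(m(s))=1+O(s)$.*

*(c) On $S^3$, the derivatives of $K$ of order $r\le N-2$ are $O(|\theta|^{N-2-r})$.*

*Proof.* In Appendix B we find a smooth $\kappa$, with $\kappa(0)=(N-1)/(N-2)$, for which (7) holds.

The differences $z^\pm(s)-u^\pm(s)$ extend smoothly through $s=0$ and are $O(s^{N-2})$. Hence $\mu(s)=s\,m(s)$ is smooth, and by (6),
$$\mu(s)=\tfrac12\big(\gamma^-(s)+\gamma^+(s)\big)+O(s^{N-1})=a+s\,ia+O(s^2).$$
This proves (b). Since $(u^-,u^+)$ is a step for $H$, the defect
$$\xi(s)=-i\big(z^+(s)-z^-(s)\big)-\nabla H(\mu(s))$$
is also smooth through $s=0$, and is $O(s^{N-2})$. By (7) and the homogeneity of $H$, we have $\langle\dot\xi(s),m(s)\rangle=0$.

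Let $S$ be the local inverse of $s\mapsto\theta(\mu(s))$, and define
$$K(z)=\big\langle\xi\big(S(\theta(z))\big),\,z\big\rangle .$$
This function is $1$-homogeneous and satisfies (c). Its gradient at $m(s)$ is
$$\xi(s)+\langle\dot\xi(s),m(s)\rangle\,\nabla(S\circ\theta)=\xi(s),$$
which gives (a). ∎

### 4.3. The escaping orbit

*Proof of Theorem 2.1.* We choose numbers $h_5>h_6>\cdots$ tending to zero. Each $h_N$ is subject to finitely many smallness conditions, which depend only on $N$, $H$, and $\psi$. Constants in this proof may depend on $N$, $H$, and $\psi$, but not on the numbers $h_N$ or on the index $j$ introduced below.

To begin with, we require that Proposition 4.1 with $P=N^2$, and Proposition 4.2, apply on $(0,h_N]$. We write $\kappa_N$, $K_N$, $z_N^\pm$ for the objects in the latter. We also require $h_N<b$ and $4h_N<N^{-2}$. Put $\theta_N=1/N$. The intervals $(\theta_N,\theta_N+4h_N]$ are then disjoint subsets of $(0,1)$. Consequently the wedges
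$$W_N=\big\{\,0<\theta-\theta_N\le4h_N,\quad|\tau|,|g|\le(\theta-\theta_N)/8\,\big\}\subset U_b$$
and their antipodes $-W_N$ are pairwise disjoint.

**The sequence.** Fix a large integer $N_0$ and put $t_0=h_{N_0}$. Given $t_j$, let $N=N(j)$ be the integer with $h_{N+1}<t_j\le h_N$. Define $t_{j+1}\in(0,t_j)$ by
$$t_j=t_{j+1}+\kappa_N(t_{j+1})\,t_{j+1}^N.\tag{8}$$
Since $\kappa_N>1$, each value of $N$ occurs only finitely often, and $t_j\to0$. Put
$$\zeta_j^\pm=e^{i\theta_N}z_N^\pm(t_{j+1}),\qquad m_j=\tfrac12(\zeta_j^-+\zeta_j^+).$$

For $j\ge1$ we have $\zeta_{j-1}^+=e^{i\beta^+}u^+(t_j)$ and $\zeta_j^-=e^{i\beta^-}u^-(t_j)$, where
$$\beta^+=\theta_{N(j-1)}+t_j^{N(j-1)},\qquad\beta^-=\theta_{N(j)}.\tag{9}$$
Let $\Sigma_j$ be the sequence given by Proposition 4.1 for these phases, with $h=t_j$ and $P=N(j)^2$. Let $Z_0,Z_1,\dots$ be the concatenation of $\Sigma_1,\Sigma_2,\dots$. We shall make it a sequence of steps for a perturbation of $H$.

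Denote by $\tilde\zeta_j^-$ the last point of $\Sigma_j$, by $\tilde\zeta_j^+$ the first point of $\Sigma_{j+1}$, and by $\tilde m_j$ their midpoint. Since $t_j$ decreases and $N(j)$ does not,
$$|\tilde\zeta_j^\pm-\zeta_j^\pm|\le t_j^{N(j)^2}.\tag{10}$$

**The perturbation.** Fix a smooth function $\chi$ supported in $(-2,2)$ with $\chi=1$ on $[-1,1]$. For $N\ge N_0$ write $\vartheta=\theta-\theta_N$. Define
$$K_N'(z)=\chi\Big(\frac{16\tau}{\vartheta}\Big)\,\chi\Big(\frac{16g}{\vartheta}\Big)\,\chi\Big(\frac{\vartheta}{2h_N}\Big)\Big(1-\chi\Big(\frac{8\vartheta}{h_{N+1}}\Big)\Big)\,K_N(e^{-i\theta_N}z)$$
on $W_N$, and $K_N'=0$ elsewhere. This function is smooth and $1$-homogeneous. On $S^3$, the derivatives of order $r$ of the cutoff factors are $O(\vartheta^{-r})$, uniformly in $h_N$ and $h_{N+1}$. Proposition 4.2(c) therefore gives
$$\|K_N'\|_{C^{N-3}}=O(h_N).$$

Let $j\ge1$ with $N(j)=N$. By Proposition 4.2(b), the cutoff factors equal one near $m_j$, so $(\zeta_j^-,\zeta_j^+)$ is a step for $H+K_N'$. By (10) and the $C^2$ bound on $K'_N$, the remaining defect satisfies
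$$\eta_j:=-i(\tilde\zeta_j^+-\tilde\zeta_j^-)-\nabla(H+K_N')(\tilde m_j)=O\big(t_j^{N^2}\big).$$

Let $B_j\subset S^3$ be the ball of radius $t_j^{N+1}$ about $c_j=\tilde m_j/|\tilde m_j|$. Its centre has coordinates $(0,0,\theta_N+t_j)+O(t_j^2)$, so $B_j\subset W_N$. If $j<j'$ and $N(j')=N$, then (8) and Proposition 4.2(b) give
$$\theta(m_j)-\theta(m_{j'})\ge\tfrac12(t_{j+1}-t_{j+2})\ge\tfrac14t_j^N .$$
Together with (10), this shows that the balls are disjoint when $h_N$ is small. Put
$$K_N''(z)=K_N'(z)+\sum_{j\ge1,\ N(j)=N}\chi\Big(\frac{2\,\big|z/|z|-c_j\big|}{t_j^{N+1}}\Big)\,\langle\eta_j,z\rangle .$$
The sum is finite. Its terms have disjoint supports, and their $C^{N-3}$ norms are $O(t_j^{N^2-(N+1)(N-3)})=O(h_N)$. Hence $K_N''$ is smooth and supported in $W_N$, and we may require
$$\|K_N''\|_{C^{N-3}}\le2^{-N}.$$
By construction, $(\tilde\zeta_j^-,\tilde\zeta_j^+)$ is a step for $H+K_N''$. Finally, define
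$$\tilde H(z)=H(z)+\sum_{N\ge N_0}\big(K_N''(z)+K_N''(-z)\big).$$
The series converges in $C^\infty$, and $\|\tilde H-H\|_{C^{N_0-3}}\le2^{2-N_0}$. The function $H$ is even, being $\mathrm U(1)$-invariant. For large $N_0$, therefore, $\tilde H$ is the Hamiltonian of a centrally symmetric table in the given neighbourhood of $\Omega$.

**The sequence is an orbit.** The point $\tilde m_j$ lies in $W_{N(j)}$ and in no other wedge, so each junction is a step for $\tilde H$. It remains to show that no midpoint $m$ of a sequence $\Sigma_j$ lies in any $\pm W_N$.

We may assume $m\in U_b$. By Proposition 4.1(b) and (9),
$$|\tau(m)|\ge t_j/2,\qquad 0<\theta(m)-\theta_M\le3t_j\le3h_M$$
for some $M\in\{N(j-1),N(j)\}$. The second condition excludes every wedge except $W_M$. In $W_M$ we would have $|\tau(m)|\le3t_j/8$, contradicting the first condition.

Thus $Z_0,Z_1,\dots$ are consecutive steps for $\tilde H$. By Lemma 3.1, the outer billiard map of the new table satisfies $|T^kZ_0|=|Z_k|$.

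**Speed.** Let $Z_k$ belong to $\Sigma_j$, and write $t=t_j$ and $N=N(j)$. Then $|Z_k|\ge1/(2t)$, so $|Z_k|\to\infty$.

By (8), each of the first $j$ decrements of the sequence $(t_i)$ is at least $t^N$, so $j\le t^{-N}$. Each of $\Sigma_1,\dots,\Sigma_j$ has at most $2t^{-N^2-5}$ points. Hence
$$k\le2t^{-N^2-N-5}\le t^{-2N^2}.\tag{11}$$
Since $\psi$ is subpolynomial, there is $C_N$ with $\psi(k)\le C_Nk^{1/(4N^2)}$ for all $k\ge1$. Our last condition is $h_N\le(2C_N)^{-2}$. It gives
$$\psi(k)\le C_Nt^{-1/2}\le\frac1{2t}\le|Z_k| .\qquad∎$$

### 4.4. The upper bound

*Proof of Theorem 2.2.* Now $H$ is the Hamiltonian of an arbitrary table. Put $H^-(z)=H(-z)$. Let $\Psi_h$ be the midpoint rule for $H$ followed by the midpoint rule for $H^-$. By (2), $\Psi_h(w)=h\,T^2(w/h)$ for $h>0$.

Apply (3). Since $\Psi_{ch}(cw)=c\Psi_h(w)$ for $c>0$, uniqueness shows that $f_j$ is homogeneous of degree $1-j$. We may take $H_1=H+H^-$. For $|z|\ge1$, the function $E=H_1+\dots+H_L$ therefore has bounded gradient and equals $H_1+O(1+\log|z|)$. In particular, there is $R$ such that $E$ is comparable to $|z|$ for $|z|\ge R$.

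Taking $h=1/|z|$ and $w=hz$ in (3) gives $T^2z=\exp(X_E)(z)+O(|z|^{-L})$. Hence, after enlarging $R$,
$$E(T^2z)-E(z)=O(|z|^{-L})\qquad\text{for }|z|\ge R .$$
Put $V=E^{L+1}$ for $|z|\ge R$, and $V=0$ otherwise. Since $|T^2z-z|\le2\operatorname{diam}\Omega$, we obtain $V(T^2z)\le V(z)+C$ for all $z\notin\Omega$. It follows that
$$|T^{2k}z|\le C'\big(|z|+k^{1/(L+1)}\big).$$
One further iterate changes the norm by a bounded amount, and $L$ is arbitrary. ∎

## 5. Example

On the unit sphere in $\mathbb R^3$, consider
$$G=2+\delta\,(x_1^2+x_3),\qquad\delta>0 .$$
The critical points are the south pole, the two maxima $(\pm\sqrt3/2,0,1/2)$, and the north pole $p$. Near $p$,
$$x_1^2+x_3=1+\tfrac12(x_1^2-x_2^2)+\cdots,$$
so $p$ is a nondegenerate saddle. Its level set contains no other critical point, and is a figure eight. Thus $G$ has a loop. For small $\delta$ it defines a collective table, which tends to the unit ball as $\delta\to0$.

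*Proof of Corollary 2.3.* Necessity follows from Theorem 2.2. For $n=2$, sufficiency follows from Theorem 2.1 and the example. Let $\tilde H$ be the resulting Hamiltonian, which is as close to $2|z|$ as we wish.

For $n>2$ and $(z,\zeta)\in\mathbb C^2\times\mathbb C^{n-2}$, put
$$\hat H(z,\zeta)=2|(z,\zeta)|+\chi\big(|\zeta|/|z|\big)\big(\tilde H(z)-2|z|\big),$$
where the second term is zero for $z=0$. This function is smooth away from the origin, even, $1$-homogeneous, and as close to $2|(z,\zeta)|$ as we wish. It therefore defines a table. Since $\nabla\hat H(z,0)=(\nabla\tilde H(z),0)$, the points $(Z_k,0)$ are consecutive steps for $\hat H$. ∎

## 6. Outlook

**Finite smoothness.** Fix $N\ge5$, and run the construction of Section 4.3 with $N(j)=N$ for all $j$, omitting the cutoff factor that contains $h_{N+1}$. The perturbation is then of class $C^{N-3}$, with norm $O(h_N)$, and (11) gives $|T^kZ_0|\ge\frac12k^{1/(2N^2)}$. Escape at a polynomial rate thus occurs in every finite smoothness class. We have not tried to optimise the exponent.

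**Analytic and generic tables.** Our construction uses cutoff functions and produces one escaping orbit for a specially chosen table. It does not decide whether real analytic or generic tables have unbounded orbits, nor whether a set of positive measure can escape.

## A. Passage near the saddle

Here we prove Lemma 3.3. In a Morse chart with $G=G(p)+xy$, the field $Y$ is a nowhere vanishing function times $(-x,y)$. After exchanging $x$ and $y$ if necessary, the value $\lambda$ of this function at the origin is positive. With $\rho=1-\lambda h$, write
$$\varphi_h(x,y)=\big(\rho x+hR^1,\ \rho^{-1}y+hR^2\big).$$
The function $R=(R^1,R^2)$ is smooth in $(x,y,h)$. It vanishes at $x=y=0$ by Lemma 3.2(b), and its derivative in $(x,y)$ vanishes at $x=y=h=0$. For small $d$ and $h$, it thus has Lipschitz constant at most $\lambda/4$ on $[-d,d]^2$ in the maximum norm.

Orbits with given $x_0$ and $y_J$ are the solutions of
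$$x_j=\rho^jx_0+h\sum_{0\le l<j}\rho^{j-1-l}R^1_l,\qquad y_j=\rho^{J-j}y_J-h\sum_{j\le l<J}\rho^{l+1-j}R^2_l,$$
where $R_l=R(x_l,y_l,h)$. Put $e_j=\sigma^j+\sigma^{J-j}\le2$, and use the norm $\max_j\max(|x_j|,|y_j|)/e_j$ on sequences. The ball of radius $d/2$ consists of sequences in $[-d,d]^2$. Since $e_l\le\sigma^{-|l-j|}e_j$, both
$$h\sum_{l<j}\rho^{j-1-l}e_l\qquad\text{and}\qquad h\sum_{l\ge j}\rho^{l+1-j}e_l$$
are at most $he_j/(\sigma-\rho)=2e_j/\lambda$.

The right-hand sides therefore define a map with Lipschitz constant at most $1/2$ on this ball. The boundary terms have norm at most $d/4$, so the ball is mapped into itself. The fixed point satisfies (4) and depends continuously on the parameters. ∎

## B. Computation of $\kappa$

Here we solve (7) for $z^-=u^-(h)$ and $z^+=e^{is^N}u^+(s)$. Regard $s,h>0$ first as independent, and define
$$F(s,h)=\int_s^h\omega\big(u^+(s)+u^-(t),\,\dot u^-(t)\big)\,dt+\omega\big(z^+-u^+(s),\,z^-\big)-\frac{N}{N-2}\,s^{N-2}.$$
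We claim that
$$dF=\omega(dz^+-dz^-,\,z^++z^-).\tag{12}$$

First, $\partial_hF=\omega(z^++z^-,\dot u^-(h))$, as required. Next, with $u^\pm$ evaluated at $s$,
$$\partial_sF=\omega(\partial_sz^+,z^-)-\omega(u^++u^-,\dot u^-)-\omega(\dot u^+,u^-)-Ns^{N-3}.$$
The curve $(u^-,u^+)$ satisfies (7), so the two middle terms add up to $\omega(\dot u^+,u^+)$. Since $|u^+|=1/s$, we also have
$$\omega(\partial_sz^+,z^+)=\omega(\dot u^+,u^+)-Ns^{N-3}.$$
This proves (12). It therefore suffices to solve $F=0$.

Write $u^\pm(t)=a/t+v^\pm(t)$. By (6), the $v^\pm$ are smooth and $v^+(0)+v^-(0)=2ia$. With $v=v^+(s)+v^-(t)$, the integrand of $F$, multiplied by $s^2$, equals
$$-\frac{s^2}{t^2}\,\omega(v,a)+s\Big(1+\frac st\Big)\,\omega\big(a,\dot v^-(t)\big)+s^2\,\omega\big(v,\dot v^-(t)\big).$$
Substitute $h=s+\kappa s^N$ and $t=s+r\kappa s^N$, where $0\le r\le1$. The last expression becomes smooth in $(s,\kappa,r)$ through $s=0$, where it equals $-\omega(2ia,a)=2$.

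The second term of $F$ is $s^{N-2}$ times the smooth function
$$\frac sh\,\omega\Big(\frac{e^{is^N}-1}{s^N}\,\gamma^+(s),\ \gamma^-(h)\Big),$$
which equals $\omega(ia,a)=-1$ at $s=0$. Hence $F=s^{N-2}\tilde F(s,\kappa)$, where $\tilde F$ is smooth and
$$\tilde F(0,\kappa)=2\kappa-1-\frac N{N-2}.$$
The implicit function theorem gives a smooth solution $\kappa(s)$ of $\tilde F=0$ with $\kappa(0)=(N-1)/(N-2)$. ∎
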